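\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Open Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
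\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\title{H\"older bounds for stationary measures near submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when the stationary measures of a random system of smooth diffeomorphisms give mass $O(\eps^\alpha)$ to the $\eps$-neighbourhood of every proper submanifold, a question raised by Goverse and Kleptsyn. In any dimension, and for any signs of the Lyapunov exponents, we show that there are only three obstructions: a common invariant measure, a stationary measure that charges a hypersurface, and a non-contracting stationary measure whose contracted curves satisfy non-random formal equations. On surfaces, the last one forces the stable direction to be non-random. For mostly contracting systems, invertible or not, we obtain a necessary and sufficient condition. The bounds persist under small perturbations, including non-stationary ones.
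\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Initial question and statement of the main result}

Consider a strongly irreducible and proximal random product of matrices with an exponential moment. By a theorem of Guivarc'h~\cite{Gu} (see also~\cite{BQ,AG}), its stationary measure on the projective space gives mass $O(\eps^\alpha)$ to the $\eps$-neighbourhood of every hyperplane. Gorodetski, Kleptsyn and Monakov~\cite{GKM} found a nonlinear counterpart for \emph{points}: if random diffeomorphisms have no common invariant measure, then every stationary measure gives mass $O(\eps^\alpha)$ to every $\eps$-ball.

Goverse and Kleptsyn~\cite{GK} showed that this does not extend to submanifolds. In their examples, a stationary measure charges a curve or a disc, although there is no common invariant measure. They asked for natural conditions under which submanifolds are not charged, or satisfy a H\"older bound \cite[Open Question~1.8]{GK}. This paper provides such conditions.

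Let $M\subset\R^D$ be a closed smooth manifold of dimension $d$, with the induced Riemannian metric. Let $\cK$ be a set of local diffeomorphisms of $M$, compact in the $C^\infty$ topology, and let $\mu$ be a probability measure on $\cK$. Finitely supported measures are allowed. Fix a nonempty compact set $X\subset M$ with $f(X)\subset X$ for all $f\in\cK$; the main case is $X=M$. Stationary and invariant measures are always probability measures on~$X$. Given independent random maps $f_1,f_2,\dots$, put
\[
F_n=f_n\circ\dots\circ f_1,\qquad x_n=F_n(x_0).
\]
The top Lyapunov exponent of an ergodic stationary measure $\nu$ is denoted by $\lambda(\nu)$, and the $\eps$-neighbourhood of a set $N$ by $U_\eps(N)$.

\begin{definition}\label{d:holder}
The system is \emph{H\"older near submanifolds of dimension $k$} if there exist $r\in\N$, $\alpha>0$ and a weak neighbourhood $\cU$ of $\mu$ among the probability measures on $\cK$ with the following property. For every closed $C^r$ submanifold $N$ of dimension at most $k$ there is $C_N$ such that
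\[
\Prob(x_n\in U_\eps(N))\le C_N\,\eps^\alpha
\]
whenever $x_0\in X$, $n\ge\log(1/\eps)$, and the laws of $f_1,\dots,f_n$, not necessarily equal, belong to~$\cU$. For $k=d-1$ we omit the dimension.
\end{definition}

In particular, $\nu(U_\eps(N))\le C_N\eps^\alpha$ for every stationary measure $\nu$ of every $\mu'\in\cU$.

One of the obstructions involves formal curves. A \emph{formal curve} at $x$ is the Taylor series $\gamma(s)=x+\sum_{l\ge1}a_l(\gamma)s^l$ of a smooth curve in $M$. Set
\[
|\gamma|_l=\max_{1\le j\le l}|a_j(\gamma)|^{1/j}.
\]
A nonconstant $\gamma$ is \emph{contracted} by the sequence $(f_n)$ if, for some $\kappa>0$, one has $|F_n\circ\gamma|_l=O(e^{-\kappa n})$ for every~$l$. The model is a one-dimensional stable manifold with its linearizing parameter.

A family $\cC$ of formal curves at $x$ has \emph{dimension at most $k$} if the formal functions $P$ at $x$ that satisfy $P\circ\gamma=O(s^{r+1})$ for all $\gamma\in\cC$ form a subspace of codimension $O(r^k)$ as $r\to\infty$. The model is the family of all curves in a germ of a $k$-dimensional submanifold.

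\begin{definition}\label{d:deg}
An ergodic stationary measure $\nu$ is \emph{$k$-degenerate} if, for every $x$ in a set of positive $\nu$-measure, there is a non-random family of formal curves at $x$, of dimension at most $k$, that contains a contracted curve with positive probability. It is \emph{degenerate} if it is $(d-1)$-degenerate.
\end{definition}

\begin{theorem}[Main result]\label{t:main}
Assume that $\cK$ consists of diffeomorphisms, and that no measure is invariant under $\mu$-almost every map.
\begin{enumerate}
\item[(a)] Suppose that no ergodic stationary measure with $\lambda(\nu)\ge0$ is degenerate. Then the system is H\"older near submanifolds if and only if no stationary measure charges a smooth hypersurface.
\item[(b)] Let $k<d$, and suppose that no ergodic stationary measure is $k$-degenerate. Then the system is H\"older near submanifolds of dimension~$k$.
\end{enumerate}
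\end{theorem}

No measure is $0$-degenerate, so for $k=0$ part (b) is the theorem of~\cite{GKM} for the present class of systems. In dimension two, degeneracy reduces to an alternative known from the work of Brown and Rodriguez Hertz~\cite{BRH}.

\begin{corollary}\label{c:surface}
A compactly supported random system of $C^\infty$ diffeomorphisms of a closed surface is H\"older near submanifolds, unless some ergodic stationary measure
\begin{itemize}
\item is invariant under almost every map, or
\item charges a smooth curve, or
\item has Lyapunov exponents $\lambda_1\ge0>\lambda_2$ and a non-random stable direction.
\end{itemize}
\end{corollary}

Call the system \emph{mostly contracting} if, for some $\ell$, one has $\E\log\|DF_\ell(x)\|<0$ for all $x\in X$. This is equivalent to $\lambda(\nu)<0$ for all ergodic stationary $\nu$; see Barrientos and Malicet~\cite{BM}. For such systems invertibility is not needed, and the criterion becomes topological.

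\begin{theorem}\label{t:contr}
For a mostly contracting system of local diffeomorphisms, the following are equivalent:
\begin{enumerate}
\item[(a)] no nonempty relatively open subset of a minimal closed $\supp\mu$-invariant set in $X$ lies in a smooth hypersurface;
\item[(b)] no stationary measure charges a smooth hypersurface;
\item[(c)] the system is H\"older near submanifolds.
\end{enumerate}
\end{theorem}

A minimal set with an isolated point is finite, because the maps are locally injective. Hence, for mostly contracting locally invertible circle maps, all stationary measures are H\"older exactly when there is no finite invariant set. This settles \cite[Open Question~1.3]{GK} for that class.

\subsection{Further discussion: the hypotheses and earlier results}

Neither the absence of an invariant measure nor the non-degeneracy can be dropped from Theorem~\ref{t:main}(a); see Example~\ref{ex:sharp}. Both are obtained by adding arbitrarily small noise.

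\begin{proposition}\label{p:generic}
Let $X=M$ and let $\cK$ consist of diffeomorphisms. Assume that, for all $x$ and $l$, the $l$-jet at $x$ of a $\mu$-random map has an absolutely continuous law. Then there is no common invariant measure and no degenerate stationary measure.
\end{proposition}

The conclusion of Theorem~\ref{t:main} holds in a neighbourhood of such a measure $\mu$, and hence for all nearby finitely supported measures. Section~\ref{s:examples} also gives criteria that involve only first derivatives.

The H\"older bounds near submanifolds that we know of concern more rigid situations. Besides the linear case, they include self-similar and conformal measures \cite{KLW,DFSU,BHZ,BY}. For certain systems close to volume-preserving ones, much stronger regularity of stationary measures is proved in~\cite{BLOR,BZ}. Theorem~\ref{t:main} requires no algebraic structure, conformality, contraction or closeness to conservative systems. Even for Zariski dense linear actions, Theorem~\ref{t:contr} extends Guivarc'h's bound to smooth submanifolds and to nonlinear perturbations (Example~\ref{ex:linear}).

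Our methods use compact support and $C^\infty$ smoothness. Moreover, we do not claim that an invariant or degenerate measure always destroys the bound. This leaves the following question.

\begin{question}
Suppose that no ergodic stationary measure has a zero Lyapunov exponent, and that no stationary measure charges a smooth hypersurface. Does every stationary measure satisfy a H\"older bound near submanifolds?
\end{question}

\subsection{Plan of the paper and sketch of the proof}

Suppose that the random trajectory ends super-exponentially close to a submanifold $N$ with probability $e^{-o(n)}$. We pull $N$ back along the trajectory. Its preimage at time $j$ depends only on the future maps, whereas $x_j$ depends only on the past ones.

Section~\ref{s:prelim} shows that, in the absence of an invariant measure, a point determined by the future cannot follow the trajectory for long. This is a finite-time relative of the invariance principle of Ledrappier~\cite{Le}.

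Section~\ref{s:contr} treats trajectories that contract on average. Along them, the renormalized equation of $N$ returns with positive frequency to a compact family of non-flat functions, and this forces a stationary measure to charge a hypersurface. Renormalizing an equation is a familiar device for linear and conformal contractions \cite{FK,Wi,FR}; here it is done for non-uniform, non-conformal ones. Theorem~\ref{t:contr} follows.

Section~\ref{s:general} proves Theorem~\ref{t:main}. Take $N$ of minimal dimension. As in the classical proof that stationary measures do not charge linear subspaces, we intersect two independent preimages of $N$; this shows that their jets are almost non-random. We then follow the preimage of $N$ by Yomdin's reparametrizations. In contracting stretches of time this costs little information. In the other stretches, non-degeneracy prevents the preimage from growing. So, if the other stretches have positive density, the future almost determines the trajectory on them, which is impossible by Section~\ref{s:prelim}. Section~\ref{s:contr} excludes the remaining case.

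Section~\ref{s:examples} contains the proofs of Corollary~\ref{c:surface} and Proposition~\ref{p:generic}, and the examples.

\section{Preliminaries}\label{s:prelim}

\subsection{A uniform version of the bound}

Write $F_{j,j'}=f_{j'}\circ\dots\circ f_{j+1}$. Fix $\Lambda\ge1$ such that $\|(Df)^{\pm1}\|\le e^\Lambda$ for all $f\in\cK$. When $\cK$ consists of diffeomorphisms, we extend the maps $f^{-1}$ to $\R^D$ with uniformly bounded derivatives of each order, and take $\Lambda$ so large that the extensions are $e^\Lambda$-Lipschitz.

For $G:M\to\R^{d-k}$, put $JG=|dG_1\wedge\dots\wedge dG_{d-k}|$. We say that $(H_k)$ holds if there exist $r\in\N$, $\alpha\in(0,1]$, $\eps_0>0$ and a neighbourhood $\cU$ of $\mu$ such that
\begin{equation}\label{e:Hk}
\Prob\bigl(|G(x_n)|\le\eps,\ JG(x_n)\ge\eps^\alpha\bigr)\le\eps^\alpha
\end{equation}
for all smooth $G$ with $\|G\|_{C^r}\le1$, all $\eps<\eps_0$, $n\ge\log(1/\eps)$, $x_0\in X$, and all laws in~$\cU$.

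A closed $C^r$ submanifold of dimension at most $k$ is a finite union of compact pieces, each contained in the regular part of the zero set of a $C^r$ map to $\R^{d-k}$. Smoothing these maps, we see that $(H_k)$ implies the property in Definition~\ref{d:holder}. Conversely, that property for $k=d-1$ prevents stationary measures from charging smooth hypersurfaces, since a small piece of a hypersurface extends to a closed one.

\subsection{The past and the future}

We use Azuma's inequality in the following form. Let $\xi_j$ be uniformly bounded random variables, where $\xi_j$ depends only on $f_1,\dots,f_{j+m}$ and $m$ is fixed. For every $\tau>0$, a sum of $n$ differences $\xi_j-\E(\xi_j\mid f_1,\dots,f_j)$ exceeds $\tau n$ in absolute value with probability exponentially small in~$n$. (Split the indices according to their residues modulo $m$.) The same holds with time reversed.

\begin{lemma}\label{l:sep}
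Assume that there is no common invariant measure. There exist $c_0,\rho_0,W_0>0$ and a neighbourhood $\cU$ of $\mu$ with the following property. Let $\cT\subset\{1,\dots,n\}$ be a non-random disjoint union of intervals of length at least $W_0$. For $j\in\cT$, let $y_j\in M$ be a function of $f_{j+1},\dots,f_n$. Then, for $x_0\in X$ and laws in $\cU$,
\[
\Prob\bigl(\dist(x_j,y_j)\le\rho_0\text{ for all }j\in\cT\bigr)\le2e^{-c_0|\cT|}.
\]
\end{lemma}

\begin{proof}
For $\varphi\in C(\cK\times M)$, consider the function
\[
x\mapsto\int\bigl(\varphi(f,f(x))-\varphi(f,x)\bigr)\,d\mu(f)
\]
on $X$. A probability measure annihilating all these functions would be a common invariant measure. By the Hahn--Banach theorem, one of them is therefore at least $1$ everywhere on~$X$. Fix the corresponding $\varphi$, put $\bar\varphi=\int\varphi(f,\cdot)\,d\mu(f)$, and consider
\[
\Sigma=\sum_{j\in\cT}\bigl(\varphi(f_j,x_j)-\bar\varphi(x_{j-1})\bigr),\qquad
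\Sigma'=\sum_{j\in\cT}\bigl(\varphi(f_j,y_j)-\bar\varphi(y_j)\bigr).
\]
If $\cU$ is small, the $j$-th term of $\Sigma$ has conditional expectation at least $0.9$ given $f_1,\dots,f_{j-1}$. The $j$-th term of $\Sigma'$ has conditional expectation at most $0.1$ given $f_{j+1},\dots,f_n$. By Azuma's inequality, $\Sigma-\Sigma'>|\cT|/2$ outside an event of probability $2e^{-c_0|\cT|}$.

Replacing $\bar\varphi(x_{j-1})$ by $\bar\varphi(x_j)$ changes $\Sigma$ by at most $2\|\bar\varphi\|_\infty|\cT|/W_0$. So, for $W_0$ large and $\rho_0$ small, the event in the statement implies $|\Sigma-\Sigma'|\le|\cT|/2$.
\end{proof}

\subsection{Yomdin's lemma}

We use the following result of Yomdin~\cite{Yo}, in the form given by Gromov \cite[\S3]{Gr}. See~\cite{Bu} for a detailed proof of the algebraic lemma behind it.

\begin{lemma}\label{l:yomdin}
There is $Y=Y(r,d,D)$ with the following property. Let $\sigma:[0,1]^d\to\R^D$ be a $C^r$ map with $\|D^r\sigma\|\le B$, where $B\ge1$. Then the preimage under $\sigma$ of the unit ball is covered by the images of at most $YB^{d/r}$ maps $\psi:[0,1]^d\to[0,1]^d$ of class $C^r$, such that the derivatives of orders $1,\dots,r$ of $\psi$ and of $\sigma\circ\psi$ have norm at most~$1$.
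\end{lemma}

Applying the lemma to $\sigma/2$ and subdividing the cubes, one obtains a list that serves a whole $C^r$-neighbourhood of $\sigma$. Thus, after increasing $Y$, the lists may be chosen to depend measurably on~$\sigma$.

\section{Contracting trajectories}\label{s:contr}

In this section the maps are only local diffeomorphisms. Put
\[
\tau_j=\log\|Df_j(x_{j-1})\|,\qquad\eps_n=e^{-(\Lambda+2)n}.
\]
For $0<\chi\le\Lambda/2$ and $G:M\to\R$, consider the event
\[
\cE_n=\bigl\{\tau_1+\dots+\tau_n\le-2\chi n,\quad|G(x_n)|\le\eps_n,\quad|dG(x_n)|\ge e^{-n}\bigr\}.
\]

\begin{proposition}\label{p:contr}
Assume that no stationary measure charges a smooth hypersurface. For every $\chi$ there exist $r$, $c>0$ and a neighbourhood $\cU$ of $\mu$ such that $\Prob(\cE_n)\le e^{-cn}$ for all large $n$, uniformly in $x_0\in X$, in the laws from $\cU$, and in $G$ with $\|G\|_{C^r}\le1$.
\end{proposition}

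The proposition also applies to the system $\mu^{*\ell}$ obtained by grouping the maps into blocks of length $\ell$. Indeed, if $\nu$ is $\mu^{*\ell}$-stationary, then $\frac1\ell\sum_{j<\ell}\mu^{*j}*\nu$ is $\mu$-stationary and dominates $\nu/\ell$.

\subsection{Renormalizing an equation}

Functions and maps near a point are written in the exponential chart at that point. Let
\[
Z_j=\{y\in M:|G(F_{j,n}(y))|\le\eps_n\}.
\]

\begin{lemma}\label{l:renorm}
Given $\chi$, there exist $t\in\N$, $p,\rho>0$, and a $C^\infty$-compact family $\cQ$ of pairs $(x,Q)$ with the following properties. Here $x\in X$, and $Q$ is a smooth function on $\overline B(x,\rho)$ whose $t$-jet vanishes nowhere. If $\|G\|_{C^{t+1}}\le1$, $n$ is large and $\cE_n$ holds, then there are at least $pn$ times $j\le(1-p)n$, called \emph{good}, such that
\begin{enumerate}
\item[(i)] $F_{j,j'}(B(x_j,\rho))\subset B(x_{j'},2\rho e^{-\chi(j'-j)})$ for $j\le j'\le n$;
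\item[(ii)] for some $(x_j,Q)\in\cQ$ one has $|Q|\le e^{-pn}$ on $Z_j\cap B(x_j,\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi_{j,j'}=\exp(\tau_{j+1}+\dots+\tau_{j'})$. Call $j<n$ \emph{hyperbolic} if $\Pi_{j,j'}\le e^{-\chi(j'-j)}$ for all $j'\in[j,n]$. By Pliss's lemma, there are $N\ge p_0n$ hyperbolic times, where $p_0=\chi/\Lambda$.

For small $\rho$ and hyperbolic $j$, we claim that on the ball of radius $2\rho$
\begin{equation}\label{e:dist}
\|DF_{j,j'}\|\le2\Pi_{j,j'},\qquad\|F_{j,j'}\|_{C^l}\le C_l\Pi_{j,j'}\quad(l\ge1).
\end{equation}
The first bound follows by induction on $j'$. On the image of the ball at time $m$, the norm of the next differential is at most $e^{\tau_{m+1}}(1+C\rho\Pi_{j,m})$, and the product of the correcting factors is at most $2$. For $l\ge2$, the chain rule writes $D^lF_{j,j'}$ as a sum over $m$ of $DF_{m+1,j'}$ applied to terms that contain at least two derivatives of $F_{j,m}$ of order less than $l$. By induction on $l$, the sum is at most $C\sum_m\Pi_{m,j'}\Pi_{j,m}^2\le C_l\Pi_{j,j'}$. This proves \eqref{e:dist}, and with it~(i).

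Set $A=(\Lambda+1)/p_0+1$ and choose $t$ with $\chi(t+1)\ge A+1$. Let $j_1<\dots<j_N$ be the hyperbolic times, and put $j_{N+1}=n$. Let $P_m$ be the Taylor polynomial of degree $t$ of $G\circ F_{j_m,n}-G(x_n)$ at $x_{j_m}$, and let $b_m$ be its norm. By \eqref{e:dist}, we have $b_m\le Cb_{m+1}$, where we take $C\ge1$. Looking at linear terms, we also have
\[
b_m\ge e^{-(\Lambda+1)n}\ge e^{-(A-1)N}.
\]

Put $u_{N+1}=\max(1,b_{N+1})$ and $u_m=\max(b_m,e^{-A}u_{m+1})$. Call $m\le N$ a \emph{record} if $u_m=b_m$. If there are $R$ records, then
\[
e^{-(A-1)N}\le u_1\le C^Re^{-A(N-R)}u_{N+1}.
\]
Since $u_{N+1}$ is bounded, $R\ge p_1n$ for large $n$, with a constant $p_1>0$. At a record $m$ we have
\begin{equation}\label{e:rec}
b_{m'}\le e^{A(m'-m)}b_m\quad(m'\ge m),\qquad e^{-A(N+1-m)}\le b_m.
\end{equation}

The function $\Delta_m=P_{m+1}\circ F_{j_m,j_{m+1}}-P_m$ has zero $t$-jet at $x_{j_m}$, and its $C^l$ norm is at most $C_lb_{m+1}$. We have the telescoping identity
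\[
P_{N+1}\circ F_{j_m,n}=P_m+\sum_{m'=m}^N\Delta_{m'}\circ F_{j_m,j_{m'}}.
\]
By \eqref{e:dist}, the $C^l$ norm of the $m'$-th summand on $B(x_{j_m},\rho)$ is at most $C_lb_{m'+1}e^{-\chi(t+1)(m'-m)}$. So, by \eqref{e:rec}, at a record the function
\[
Q=b_m^{-1}\,P_{N+1}\circ F_{j_m,n}
\]
is bounded in every $C^l$ by a constant depending only on $l$, $\chi$ and $\cK$. Its $t$-jet at $x_{j_m}$ has norm $1$. Let $\cQ$ consist of all pairs with these bounds and this normalization, and decrease $\rho$ so that their $t$-jets vanish nowhere.

Finally, Taylor's formula for $G$ at $x_n$ and \eqref{e:rec} give, on $Z_{j_m}\cap B(x_{j_m},\rho)$,
\[
|Q|\le b_m^{-1}\bigl(2\eps_n+Ce^{-\chi(t+1)(N+1-m)}\bigr)\le2e^{-n}+Ce^{-(N+1-m)}.
\]
The times $j_m$ coming from the first half of the records are therefore good, with $p=p_1/3$.
\end{proof}

\subsection{Avoiding a compact family of zero sets}

\begin{proof}[Proof of Proposition~\ref{p:contr}]
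Take $t,p,\rho,\cQ$ from Lemma~\ref{l:renorm}, and let $r=t+1$. Fix a $\rho/3$-dense subset of $X$, consisting of $b$ points, and put $\eta=p^2/(8b^2)$. For $(x,Q)\in\cQ$, let
\[
V(x,Q,\delta)=\{y\in B(x,\rho):|Q(y)|<\delta\}.
\]

There exist $\delta>0$ and $m_*$ such that, for the i.i.d.\ system with law $\mu$,
\begin{equation}\label{e:cesaro}
\frac1{m_0}\sum_{m=1}^{m_0}\Prob\bigl(F_m(y)\in U_{2\delta}(V(x,Q,\delta))\bigr)\le\frac\eta2
\end{equation}
for all $m_0\ge m_*$, $y\in X$ and $(x,Q)\in\cQ$. Otherwise, by compactness, a limit of Ces\`aro averages would be a stationary measure charging the zero set of some function $Q$ from $\cQ$. At each zero of $Q$, some partial derivative of $Q$ vanishes and has nonzero differential. Hence this zero set is covered by countably many smooth hypersurfaces, a contradiction.

Choose $m_1$ with $2\rho e^{-\chi m_1}<\delta$, and then $m_0\ge\max(m_*,10m_1/p^2)$. If $\cU$ is small, \eqref{e:cesaro} holds for all laws in $\cU$ with $U_{2\delta}$ replaced by $U_\delta$ and $\eta/2$ by $\eta$.

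For each point $a$ of the dense subset, consider $Z_j\cap\overline B(a,\rho/3)$. Let $Y_j$ be the union of those of these sets that are contained in some $V(x,Q,\delta)$. The set $Y_j$ depends only on $f_{j+1},\dots,f_n$. Define
\[
\xi_j=\frac1{m_0}\sum_{m=1}^{\min(m_0,j)}\#\{a:F_{j-m,j}(a)\in U_\delta(Y_j)\}.
\]
Then $\E(\xi_j\mid f_{j+1},\dots,f_n)\le b^2\eta=p^2/8$. By Azuma's inequality with time reversed, the event $\sum_j\xi_j\ge p^2n/4$ is exponentially unlikely.

It remains to see that $\cE_n$ implies this event. For large $n$, property (ii) gives $x_j\in Y_j$ at every good time $j$. By (i), each pair of good times $j'<j$ with $m_1\le j-j'\le m_0$ then contributes at least $1/m_0$ to $\xi_j$. Split the times into intervals of length $m_0$. By the Cauchy--Schwarz inequality, the number of such pairs is at least
\[
\frac{(pn)^2}{2\lceil n/m_0\rceil}-m_1n\ge\frac{p^2m_0n}4.\qedhere
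\]
\end{proof}

\subsection{Mostly contracting systems}

\begin{proof}[Proof of Theorem~\ref{t:contr}]
We use the following fact from \cite[Chapter~1]{BM}: for a mostly contracting system, the minimal closed invariant sets are exactly the supports of the ergodic stationary measures. In particular, (b) implies (a). We have already noted that (c) implies~(b).

For the two remaining implications, group the maps into blocks so that $\E\log\|Df(x)\|\le-4\chi$ on $X$ for some $\chi>0$. By Azuma's inequality, for laws near $\mu$, the bound $\tau_1+\dots+\tau_n\le-2\chi n$ fails with exponentially small probability.

Assume (b). Proposition~\ref{p:contr} shows that the event $|G(x_n)|\le\eps_n$, $|dG(x_n)|\ge e^{-n}$ is exponentially unlikely. Apply this to the last $\lfloor c'\log(1/\eps)\rfloor$ blocks of a trajectory, with a small constant $c'$. This gives $(H_{d-1})$, and hence~(c).

Now suppose that (b) fails. Then some ergodic stationary measure $\nu$ charges a compact set $Y$ on which $G=0$ and $dG\ne0$, for a smooth $G$ with $\|G\|_{C^{t+1}}\le1$. Let $x_0$ have law $\nu$. For large $n$, the events $\cE_n$ and $x_n\in Y$ hold together with probability at least $\nu(Y)/2$. Put
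\[
\delta_n=2\rho e^{-\chi pn},\qquad\phi_j=\nu\bigl(F_{j,n}^{-1}(U_{\delta_n}(Y)\setminus Y)\bigr).
\]
By stationarity, $\E\phi_j=\nu(U_{\delta_n}(Y)\setminus Y)\to0$. Thus we can choose, for each large $n$, an outcome with $x_n\in Y$ and a good time $j$ with $x_j\in\supp\nu$, in such a way that $\phi_j\to0$.

By (i), all of $B(x_j,\rho)$, apart from a set of $\nu$-measure at most $\phi_j$, is mapped into $Y$ and hence lies in $Z_j$. Passing to a limit in (ii), we get $(x,Q)\in\cQ$ such that $x\in\supp\nu$ and $Q$ vanishes on $O=\supp\nu\cap B(x,\rho)$. The $t$-jet of $Q$ at $x$ is nonzero. So some partial derivative of $Q$ vanishes on $O$ while its differential is nonzero at a point of $O$. Near that point, $\supp\nu$ lies in a smooth hypersurface, and (a) fails.
\end{proof}

\section{General systems: proof of the main result}\label{s:general}

We prove $(H_k)$ by induction on $k$, either under the assumptions of Theorem~\ref{t:main}(b), or under those of (a) together with the absence of charged hypersurfaces. Throughout this section we suppose that $(H_k)$ fails, while $(H_{k-1})$ holds if $k\ge1$, and we look for a contradiction.

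For every $i\in\N$, inequality \eqref{e:Hk} fails for some $G$ and $\eps<e^{-i}$, with $r=i$, $\alpha=1/i$, and laws within distance $1/i$ of $\mu$. We suppress the index $i$ and put
\[
\delta=\eps^{1/i},\qquad n=\lfloor i^{-1/2}\log(1/\eps)\rfloor,\qquad S=\{|G|\le\eps,\ JG\ge\delta\}.
\]
Renumber the maps so that the last $n$ of them are $f_1,\dots,f_n$. The point $x_0$ is now random, and is produced by at least $\log(1/\eps)-n$ earlier steps. As $i\to\infty$,
\[
n\to\infty,\qquad\delta=e^{-o(n)},\qquad\Prob(x_n\in S)>\delta.
\]

A quantity is \emph{controlled} if it is at most $e^{Cn}$ with $C$ independent of $i$. It is \emph{negligible} if, for every $A$, it is at most $e^{-An}$ for all large $i$. Thus $\eps$ is negligible, and the derivatives of any fixed order of $G$ and of $F_{j,j'}^{\pm1}$ are controlled.

\subsection{Non-random jets}

Let $J_x^r$ be the algebra of $r$-jets of functions at $x$, with a norm depending continuously on $x$. Let $\cZ$ be the compact space of tuples $z=(x,I^1,I^2,\dots)$, where $x\in X$ and $I^r\subset J_x^r$ is a linear subspace of codimension $\binom{r+k}k$. Every $f\in\cK$ acts on $\cZ$, sending $x$ to $f(x)$ and $I^r$ to $\{P:P\circ f\in I^r\}$.

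\begin{lemma}\label{l:jets}
There exist a non-random point $z_0\in\cZ$ and an event $E$ of probability at least $e^{-o(n)}$ with the following property. Write $z_j=F_j(z_0)=(x_j,I_j^1,I_j^2,\dots)$. On $E$ one has $x_n\in S$, and for every fixed $r$:
\begin{itemize}
\item[$(*)$] if $\gamma$ is an $r$-jet of a curve at $x_j$ with controlled coefficients, and the $r$-jet of $G\circ F_{j,n}\circ\gamma$ is negligible, then the $r$-jet of $P\circ\gamma$ is negligible for all $P\in I_j^r$ of norm~$1$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply an independent copy $f'_1,\dots,f'_n$ of the maps to the same point $x_0$. By the Cauchy--Schwarz inequality, both trajectories end in $S$ with probability at least $\delta^2$. Put $\Phi=G\circ F_n$ and $\Phi'=G\circ F'_n$. On this event, $|\Phi(x_0)|,|\Phi'(x_0)|\le\eps$, and the numbers $1/J\Phi(x_0)$, $1/J\Phi'(x_0)$ are controlled.

Fix finitely many vector fields spanning every tangent space. For each $(d-k+1)$-tuple $\beta$ of them, define a vector field $V_\beta$ by
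\[
V_\beta h=(d\Phi_1\wedge\dots\wedge d\Phi_{d-k}\wedge dh)(\beta).
\]
These fields span $\ker d\Phi$ wherever $J\Phi\neq0$, and $|V_\beta h|\le C\,J(\Phi,h)$. The functions $V_{\beta_1}\cdots V_{\beta_l}\Phi'_a$, where $\Phi'_a$ is a component of $\Phi'$, will be called \emph{tangential derivatives} of order $l$. For $k=0$ they vanish when $l\ge1$, and the next paragraph is not needed.

Fix $r$ and $A\ge0$. We claim that, for large $i$, the probability that both trajectories end in $S$ and some tangential derivative of order at most $r$ exceeds $e^{-An}$ at $x_0$ is at most $e^{-n}$. Let $r'$ and $\alpha$ be given by $(H_{k-1})$. Choose $B\ge1$ so that $\|(\Phi,h)\|_{C^{r'}}\le e^{Bn}$ for all tangential derivatives $h$ of order less than $r$. Put
\[
A_r=A,\qquad A_{l-1}=(A_l+dB+2)/\alpha.
\]
On the event in question there is a smallest $l$ such that some tangential derivative of order $l$ exceeds $e^{-A_ln}$ at $x_0$. As $\eps$ is negligible, $l\ge1$. Write that derivative as $V_\beta h$, and put $\eta=e^{-A_{l-1}n}$ and $\widetilde G=e^{-Bn}(\Phi,h)$. Then
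\[
\|\widetilde G\|_{C^{r'}}\le1,\qquad|\widetilde G(x_0)|\le\eta,\qquad J\widetilde G(x_0)\ge\eta^\alpha.
\]
The map $\widetilde G$ is independent of $x_0$, and $x_0$ is produced by more than $\log(1/\eta)$ steps. By $(H_{k-1})$, the probability of these inequalities is at most $\eta^\alpha\le e^{-2n}$. Summing over the finitely many choices of $l$ and $h$ proves the claim.

Let $r$ and $A$ grow slowly with $i$. By Fubini's theorem, we can fix $x_0$ and $f'_1,\dots,f'_n$ so that, on an event $E$ of probability at least $\delta^2/2$, both trajectories end in $S$ and the tangential derivatives of each fixed order are negligible at~$x_0$.

Complete $\Phi$ by $k$ local coordinates $y$ to a chart at $x_0$ whose jets and inverse jets are controlled. The fields $\partial/\partial y_a$ are combinations of the $V_\beta$ with coefficients whose jets are controlled. Hence, on $E$, the derivatives of $\Phi'$ in the variables $y$ alone are negligible at $x_0$. It follows that in $J_{x_0}^r$ each component of $\Phi'$ is, up to a negligible error, a combination of the components of $\Phi$ with controlled coefficients from $J_{x_0}^r$.

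Let $I_0^r$ be the ideal generated by the components of $\Phi'-\Phi'(x_0)$. Completing $\Phi'$ to a chart in the same way, we see that this ideal has codimension $\binom{r+k}k$, and that its elements of controlled norm are combinations of these generators with controlled coefficients. Thus, for $P\in I_j^r$ of norm $1$, the jet $P\circ F_j$ is a controlled combination of the components of $\Phi$, up to a negligible error. Substituting the curve $F_j^{-1}\circ\gamma$ gives $(*)$.
\end{proof}

From now on $z_0$ is fixed, and probabilities refer to $f_1,\dots,f_n$.

\subsection{Coding the trajectory backwards}\label{ss:coding}

Let $c_0,\rho_0,W_0$ be given by Lemma~\ref{l:sep}, and put $C_0=d\log\lceil2e^\Lambda\rceil$. Choose the following parameters, independent of $i$, in this order:
\begin{itemize}
\item $\theta\in(0,1)$, and $\kappa\in(0,1)$ with $(5d+C_0)\kappa<c_0\theta/2$;
\item integers $q>(\Lambda+1)/\kappa$ and $r>\max(q,2d\Lambda/\kappa)$;
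\item an integer $L$ with $Y\cdot(2e^{\Lambda L})^{d/r}\le e^{\kappa L}$, where $Y$ is from Lemma~\ref{l:yomdin};
\item a small $\rho\le\min(1,\rho_0/\sqrt d)$, a finite set $\cN\subset X$, and a large multiple $W\ge W_0$ of~$L$.
\end{itemize}
A \emph{disc} is a $C^r$ map $\sigma:[0,1]^d\to M$ with $\|D^l\sigma\|\le\rho$ for $1\le l\le r$. If $g$ is a composition of $m\le L$ inverses of maps from $\cK$, then, for $\rho$ small enough,
\begin{equation}\label{e:disc}
\|D^l(g\circ\sigma)\|\le e^{\Lambda m}\rho+C\rho^2\le2e^{\Lambda m}\rho\qquad(1\le l\le r).
\end{equation}

Near a point of $S$, the implicit function theorem gives a chart whose last $d-k$ coordinates are $G$. It is defined on a ball of radius $\delta^C$, and the $C^r$ norms of the chart and of its inverse are at most $\delta^{-C}$. In such charts take boxes with $k$ sides of length $\delta^{C'}$, for a large constant $C'$, and $d-k$ sides equal to $[-\eps,\eps]$. In this way $S$ is covered by $e^{o(n)}$ non-random \emph{initial discs} $\sigma$, for which $\|G\circ\sigma\|_{C^r}$ is negligible.

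Choose a residue modulo $W$. A \emph{window} is an interval $[w-W,w]\subset[0,n]$ with $w$ in this residue class. Suppose that $x_n\in S$, and start with an initial disc containing $x_n$. Given a disc $\sigma$ with $x_w=\sigma(u)$, we produce a disc containing an earlier point of the trajectory by one of three moves.

\emph{Plain step.} Divide $[0,1]^d$ into $e^{C_0}$ equal cubes, and let $\psi$ be the affine parametrization of one containing $u$. By \eqref{e:disc}, $f_w^{-1}\circ\sigma\circ\psi$ is a disc containing $x_{w-1}$. This move is always available.

\emph{Tame window.} Divide $[0,1]^d$ into $\lceil e^{3\kappa W}\rceil^d$ equal cubes, and let $\psi$ parametrize one containing $u$. The window $[w-W,w]$ is \emph{tame} if $F_{j,w}^{-1}\circ\sigma\circ\psi$ is a disc for every $j$ in it. In that case we take the disc with $j=w-W$.

\emph{Shadowed window.} The window is \emph{shadowed} if some $a\in\cN$ satisfies $\dist(F_{w-W,j}(a),x_j)<\rho$ for every $j$ in it. In that case we go back $L$ steps at a time. At each stage we apply Lemma~\ref{l:yomdin} to the pulled-back disc, centred at the current point of the orbit of $a$ and rescaled by $1/\rho$. By \eqref{e:disc}, this yields at most $e^{\kappa L}$ discs, one of which contains the current point of the trajectory. Altogether there are at most $|\cN|e^{\kappa W}$ choices.

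Windows crossed by plain steps are called \emph{plain}; the fewer than $2W$ steps outside the windows are also plain. A \emph{code} records the initial disc, the type of each window, and the indices of all choices made. A code and the maps $f_{w+1},\dots,f_n$ determine the disc at the end $w$ of every window.

Each such disc has the form $\sigma=F_{w,n}^{-1}\circ\sigma_0\circ\psi_1\circ\dots\circ\psi_m$, where $\sigma_0$ is initial, $m\le n$, and the derivatives of the reparametrizations are bounded by $1$. Therefore
\begin{equation}\label{e:thin}
\|G\circ F_{w,n}\circ\sigma\|_{C^r}\ \text{ is negligible.}
\end{equation}

\begin{lemma}\label{l:code}
Let $W$ be large in terms of the preceding parameters. For large $i$, the probability that $x_n\in S$ and the trajectory has a code with at least $\theta n/W$ tame windows and at most $\kappa n/W$ plain windows is at most $2e^{-c_0\theta n/2}$.
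\end{lemma}

\begin{proof}
The number of such codes is at most
\[
e^{o(n)}\bigl(3|\cN|\lceil e^{3\kappa W}\rceil^d\bigr)^{n/W}e^{C_0(\kappa n+2W)}\le e^{(5d+C_0)\kappa n}.
\]
Fix one of them. If it declares the window $[w-W,w]$ tame, with disc $\sigma$ and cube $\psi$, put
\[
y_j=F_{j,w}^{-1}(\sigma(\psi(0)))\qquad(w-W<j\le w).
\]
(If the code produces no disc $\sigma$, use a fixed point of $M$ instead.) The point $y_j$ is a function of $f_{j+1},\dots,f_n$. When the trajectory has this code, $x_j$ and $y_j$ lie in a common disc, so $\dist(x_j,y_j)\le\rho_0$. By Lemma~\ref{l:sep}, this has probability at most $2e^{-c_0\theta n}$. Sum over the codes.
\end{proof}

\subsection{Windows that are not tame produce contracted curves}

Let $\Omega=\cK^\N$, and let $T(z,\omega)=(\omega_1(z),(\omega_2,\omega_3,\dots))$ be the skew product on $\cZ\times\Omega$. Continue the sequence $f_1,\dots,f_n$ arbitrarily, and write $\hat z_j=(z_j,(f_{j+1},f_{j+2},\dots))$.

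Let $p>0$ and $K_1,K_2,\dots$ be constants, to be specified below, that depend only on $\cK$, $\kappa$ and $q$. For $m\ge q$, let $\cW_m$ be the set of pairs $(z,\omega)$, with $z=(x,I^1,\dots)$, for which some $m$-jet $\gamma$ of a curve at $x$ satisfies:
\begin{itemize}
\item $|\gamma|_q=1$, and $|\omega_j\circ\dots\circ\omega_1\circ\gamma|_l\le K_le^{-\kappa j}$ for $0\le j\le m$ and $l\le m$;
\item for $l\le m$ and $P\in I^l$ of norm $1$, the coefficients of the $l$-jet of $P\circ\gamma$ are at most $1/m$ in absolute value.
\end{itemize}
These sets are compact and decreasing. If $(z,\omega)\in\cW=\bigcap_m\cW_m$, then by a diagonal argument $\omega$ contracts a curve from the family
\begin{equation}\label{e:family}
\cC(z)=\{\gamma:\ P\circ\gamma=O(s^{l+1})\text{ for all $l$ and all }P\in I^l\}.
\end{equation}
This family has dimension at most $k$. Let $B_W$ be the closed set of points of $\cZ\times\Omega$ whose iterates under $T^0,\dots,T^{W-1}$ visit $\cW_m$ at least $pW/2$ times.

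\begin{lemma}\label{l:tame}
Let $q\le m<r$, let $W$ be large, and then let $i$ be large. Suppose that $E$ holds and $\hat z_{w-W}\notin B_W$. Then the window $[w-W,w]$ is tame, for any disc $\sigma$ through $x_w$ produced by the moves above.
\end{lemma}

\begin{proof}
Write $x_w=\sigma(u)$. For a unit vector $v\in\R^d$, let $\gamma_w$ be the $r$-jet of $s\mapsto\sigma(u+sv)$, and let $\gamma_j=F_{j,w}^{-1}\circ\gamma_w$. Note that $|\gamma_w|_r\le1$.

\emph{Step 1: $|\gamma_j|_q\le e^{2\kappa W}$ for all $v$ and all $j$ in the window.} By the chain rule,
\begin{equation}\label{e:coef}
|a_l(\gamma_{j-1})|\le e^\Lambda|a_l(\gamma_j)|+C_l|\gamma_j|_{l-1}^l,
\end{equation}
where the last term is absent for $l=1$. In particular, the numbers $b_j=|\gamma_j|_q$ satisfy $b_{j-1}\le C_*b_j$, with $C_*\ge2$ depending only on $\cK$ and $q$.

Suppose that some $b_j$ exceeds $e^{2\kappa W}$. Put $u_w=1$ and $u_j=\max(b_j,e^\kappa u_{j+1})$, and call $j<w$ a record if $u_j=b_j$. If the window contains $R$ records, then $e^{2\kappa W}\le e^{\kappa W}C_*^R$. Hence $R\ge pW$, where $p=\kappa/\log C_*$.

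Fix a record $j$, and rescale all the curves by setting $\tilde\gamma_{j'}(s)=\gamma_{j'}(s/b_j)$. Then
\[
|\tilde\gamma_j|_q=1,\qquad|\tilde\gamma_{j'}|_q\le e^{-\kappa(j'-j)}\quad(j\le j'\le w),\qquad|\tilde\gamma_w|_r\le e^{-\kappa(w-j)}.
\]
Put $K_l=1$ for $l\le q$. We show by induction that $|\tilde\gamma_{j'}|_l\le K_le^{-\kappa(j'-j)}$ for $q<l\le r$ as well. Iterating \eqref{e:coef}, we get
\[
|a_l(\tilde\gamma_{j'})|\le e^{\Lambda(w-j')}e^{-\kappa l(w-j)}+C_lK_{l-1}^l\sum_{j''>j'}e^{\Lambda(j''-j')}e^{-\kappa l(j''-j)}.
\]
Since $\kappa l>\Lambda$, the right-hand side is at most $K_l^le^{-\kappa l(j'-j)}$, for a suitable $K_l\ge K_{l-1}$ independent of $r$, $W$ and $i$.

By \eqref{e:thin}, property $(*)$ applies to $\tilde\gamma_j$. Hence $\hat z_j\in\cW_m$ for every record $j\le w-m$, once $i$ is large. There are at least $pW-m\ge pW/2$ such records, which contradicts $\hat z_{w-W}\notin B_W$.

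\emph{Step 2: the window is tame.} Let $\psi$ be as in the definition of a tame window. Put $\sigma_j=F_{j,w}^{-1}\circ\sigma\circ\psi$ and $\vartheta=e^{-\kappa W}$. By Step 1 and polarization, $\|D^l\sigma_j\|\le C\vartheta^l$ at the point $\psi^{-1}(u)$, for $1\le l\le q$. Let $M_j$ be the supremum over the cube of the norms $\|D^l\sigma_j\|$ with $q<l\le r$. By Taylor's formula,
\[
\|D^l\sigma_j\|\le C(\vartheta^l+M_j)\qquad(1\le l\le r)
\]
on the whole cube. As long as $M_j\le\vartheta$, the chain rule therefore gives
\[
M_{j-1}\le(e^\Lambda+C\vartheta)M_j+C\vartheta^{q+1}.
\]
Since $M_w\le\vartheta^{q+1}$ and $\kappa q>\Lambda+1$, induction shows that, for large $W$,
\[
M_j\le Ce^{(\Lambda+1)W}\vartheta^{q+1}\le\vartheta
\]
throughout the window. Thus all derivatives of $\sigma_j$ of orders $1,\dots,r$ are at most $C\vartheta\le\rho$.
\end{proof}

\subsection{Concluding the proof}

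\begin{proof}[Proof of Theorem~\ref{t:main}]
We first select one trajectory for each $i$. Consider the following countably many events.
\begin{enumerate}
\item[(1)] For a continuous function $\phi(z,\omega_1,\dots,\omega_m)$ from a countable dense family, and a rational $\tau>0$: the averages over $j<n$ of $\phi(\hat z_j)$ and of $\int\phi(z_j,\cdot)\,d\mu^m$ differ by more than $\tau$.
\item[(2)] The events of Lemma~\ref{l:code}, for all residues and all admissible parameters with $\theta,\kappa,\rho$ rational and $\cN$ contained in a fixed countable dense subset of $X$.
\item[(3)] In case (a) only: the events of Proposition~\ref{p:contr} for the function $G_1$, for rational $\chi$, and for the last $\lfloor n/\ell\rfloor$ blocks of length $\ell$, where $\ell\in\N$.
\end{enumerate}
Each of them has probability exponentially small in $n$; for (1) this is Azuma's inequality. Since $\Prob(E)\ge e^{-o(n)}$, we can choose outcomes in $E$ so that each of these events is avoided for all large~$i$.

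Pass to a subsequence along which $\frac1n\sum_{j<n}\delta_{\hat z_j}$ converges to a measure $\hat\nu$. This measure is $T$-invariant and, by (1), has the form $\zeta\times\mu^\N$. The projection $\nu$ of $\zeta$ to $X$ is therefore stationary. Let $\lambda(x)$ be the top Lyapunov exponent of the ergodic component of $x$.

In case (a), let $X^+\subset\cZ\times\Omega$ be the set where $\lambda(x)\ge0$. In case (b), let $X^+$ be the whole space. In both cases $X^+$ is $T$-invariant modulo null sets. We claim that
\begin{equation}\label{e:null}
\hat\nu(X^+)=0.
\end{equation}

Suppose that $\hat\nu(X^+)>3\theta$ for a rational $\theta>0$, and choose $\kappa$ and $q$ as in Section~\ref{ss:coding}. We have $\hat\nu(\cW\cap X^+)=0$. Indeed, otherwise Fubini's theorem and the families \eqref{e:family} would exhibit a $k$-degenerate ergodic component of $\nu$, with non-negative top exponent in case (a). So we can fix $m$ with $\hat\nu(\cW_m\cap X^+)\le p\theta\kappa/4$. By invariance and Markov's inequality, for every $W$,
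\[
\hat\nu(B_W\cap X^+)\le\theta\kappa/2.
\]

Next choose $r>m$, $L$ and $\rho$. Let $O_W$ be the open set of pairs $(z,\omega)$ for which the window $[0,W]$ of the corresponding trajectory is shadowed. Outside $X^+$ all Lyapunov exponents are negative. By the stable manifold theorem~\cite{LQ}, for almost every pair outside $X^+$, all points sufficiently close to $x$ stay $\rho$-close to its trajectory forever. Hence, for a sufficiently dense $\cN$ and every $W$, the complement of $X^+\cup O_W$ has measure at most $\theta\kappa/2$.

Finally, choose $W$ large enough for Lemmas~\ref{l:code} and~\ref{l:tame}. The closed set $B_W\setminus O_W$ has measure at most $\theta\kappa$, and the open complement of $B_W$ has measure greater than $5\theta/2$. By weak convergence, for large $i$,
\[
\#\{j<n:\hat z_j\notin B_W\}-\kappa^{-1}\#\{j<n:\hat z_j\in B_W\setminus O_W\}\ge\tfrac54\theta n.
\]
For a residue modulo $W$, let $N_1$ be the number of windows with $\hat z_{w-W}\notin B_W$, and $N_2$ the number with $\hat z_{w-W}\in B_W\setminus O_W$. Averaging over the residues, we find one with $N_1-N_2/\kappa\ge\theta n/W$. Then $N_1\ge\theta n/W$ and $N_2\le\kappa n/W$.

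By Lemma~\ref{l:tame}, the $N_1$ windows of the first kind can be crossed as tame ones. All but $N_2$ of the others are shadowed. Thus an event of type (2) occurs for infinitely many $i$, contrary to the choice of the trajectories. This proves \eqref{e:null}.

In case (b), \eqref{e:null} is already a contradiction. In case (a), it gives $\int\lambda\,d\nu<0$, so $\int\log\|DF_{\ell_0}\|\,d\hat\nu<0$ for some $\ell_0$. Hence, for some $c>0$ and all large $i$,
\[
\frac1{\ell_0}\sum_{j<n}\log\|DF_{j,j+\ell_0}(x_j)\|\le-cn.
\]
Cut a block of length $\ell$ into sub-blocks of length $\ell_0$ in all $\ell_0$ possible ways, and average. This gives
\[
\log\|DF_{w-\ell,w}(x_{w-\ell})\|\le\frac1{\ell_0}\sum_{w-\ell\le j<w}\log\|DF_{j,j+\ell_0}(x_j)\|+3\ell_0\Lambda.
\]
For large $\ell$, the sum of the left-hand sides over the last $\lfloor n/\ell\rfloor$ blocks is therefore at most $-cn/2$. Moreover, $G_1(x_n)$ is negligible and $|dG_1(x_n)|\ge e^{-o(n)}$. So an event of type (3) occurs for infinitely many $i$, again a contradiction.

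This proves $(H_k)$ and completes the induction. The converse implication in (a) was noted in Section~\ref{s:prelim}.
\end{proof}

\section{Checking the hypotheses and examples}\label{s:examples}

In this section, curves and functions are written in exponential charts. This changes each $|\gamma|_l$ only by a bounded factor. The \emph{order} of a nonconstant curve is the index of its first nonzero coefficient, which we call its \emph{leading vector}.

\subsection{First-order criteria}

Let $E^s(x,\omega)\subset T_xM$ be the space of vectors that the sequence $\omega$ contracts exponentially. It contains the leading vector of every contracted curve.

\begin{lemma}\label{l:cone}
The leading vectors of a family of curves of dimension at most $k$ lie in a countable union of algebraic cones of dimension at most~$k$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the smallest algebraic cone containing the leading vectors of the curves of order $e$ in the family. In each degree up to $m$, choose a complement to the homogeneous polynomials vanishing on $\Gamma$. The sum of these complements has dimension at least $cm^{\dim\Gamma}$. If $P\neq0$ belongs to this sum, its lowest homogeneous part is nonzero on the leading vector of some curve $\gamma$ of order $e$ in the family, so $P\circ\gamma$ has order at most $em$. Hence $cm^{\dim\Gamma}=O((em)^k)$.
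\end{proof}

Consequently, $\nu$ is not $1$-degenerate if, for $\nu$-almost every $x$, no fixed nonzero vector lies in $E^s(x,\omega)$ with positive probability. Likewise, $\nu$ is not $k$-degenerate if $k+\dim E^s\le d$ and, for almost every $x$, the law of $E^s(x,\omega)$ charges no proper algebraic subset of the Grassmannian. Indeed, the subspaces of that dimension which meet a $k$-dimensional cone nontrivially lie in such a subset.

\begin{proof}[Proof of Corollary~\ref{c:surface}]
By Theorem~\ref{t:main}(a), it suffices to show that a degenerate ergodic measure with $\lambda_1\ge0$ has a non-random stable direction. For such a measure $E^s$ is a line, and by Lemma~\ref{l:cone} its law has an atom for a set of points $x$ of positive measure.

Let $h(x)$ be the largest mass of an atom of this law. Equivariance of $E^s$ gives $h(x)\le\int h(f(x))\,d\mu(f)$. By stationarity and ergodicity, $h$ is almost everywhere equal to a constant $h_0>0$. The conditional probability that $E^s(x,\omega)$ equals a given line, given the first $n$ maps, is at most $h(x_n)=h_0$. By L\'evy's zero--one law, it tends to $1$ on the event that equality holds. Thus $h_0=1$.
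\end{proof}

\subsection{Adding noise}

Let $V_1,V_2,\dots$ be a dense sequence of smooth vector fields, let $\xi_j$ be independent and uniform in $[-1,1]$, and let $t_j>0$ be small and decrease sufficiently fast. Composing any system with the random diffeomorphism $x\mapsto\exp_x\bigl(\sum_jt_j\xi_jV_j(x)\bigr)$ gives a compactly supported system that satisfies the assumption of Proposition~\ref{p:generic}.

\begin{proof}[Proof of Proposition~\ref{p:generic}]
Every stationary measure is absolutely continuous. If it were invariant, its density would satisfy $h(f(x))|\det Df(x)|=h(x)$ for some $x$ with $h(x)>0$ and almost every $f$. This contradicts the absolute continuity of the law of the $1$-jet.

Fix $x$, a nonempty family $\cC$ at $x$ of dimension at most $d-1$, a rational $\kappa>0$, and an integer $q>\Lambda/\kappa$. Put $m=dq+1$ and $L=qm$. For large $t'$, the polynomials of degree at most $t'$ form a space whose dimension exceeds any fixed multiple of $(Lt')^{d-1}$. So there is a nonzero polynomial $P$, of some order $t\ge1$ at $x$, with $P\circ\gamma=O(s^{Lt+1})$ for all $\gamma\in\cC$. We show that almost surely no curve contracted at rate $\kappa$ satisfies this relation.

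Condition on $x_1$ and on $f_2,f_3,\dots$. Let $\Gamma$ be the set of curves at $x_1$ that these maps contract at rate $\kappa$. For $\gamma\in\Gamma$ and $l>q$,
\[
(DF_{1,n})^{-1}a_l(F_{1,n}\circ\gamma)=a_l(\gamma)+\pi_{n,l}\bigl(a_1(\gamma),\dots,a_{l-1}(\gamma)\bigr)\longrightarrow0,
\]
where $\pi_{n,l}$ are polynomial maps of degree at most $l$ without constant term. Hence every $\gamma\in\Gamma$ has order at most $q$. Moreover, on $\Gamma$ the coefficient $a_l$ is a pointwise limit of polynomials of bounded degree in the lower coefficients, and so agrees with such a polynomial. Thus the $Lt$-jets of curves from $\Gamma$ lie in a semialgebraic set of dimension at most $dq$, consisting of jets of order at most~$q$.

Fix one jet $\gamma$ from this set, of order $e\le q$. Consider the $Lt$-jets $g$ of maps sending $x_1$ to $x$ that satisfy
\begin{equation}\label{e:contact}
P\circ g\circ\gamma=O(s^{Lt+1}).
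\end{equation}
Choose a linear form $\varphi$ such that $\varphi\circ\gamma$ has order $e$, and a vector $v$ on which the lowest homogeneous part of $P$ is nonzero. For any $g$, the Weierstrass and Puiseux theorems give
\[
P\bigl(g(\gamma(s))+yv\bigr)=\text{unit}\cdot\prod_{a=1}^t\bigl(y-y_a(s)\bigr).
\]
If $g+v\sum_{l=1}^mc_l\varphi^l$ satisfies \eqref{e:contact}, then $\sum_lc_l(\varphi\circ\gamma)^l$ agrees with one of the series $y_a$ to order greater than $L\ge em$. This leaves at most $t$ possibilities for $(c_1,\dots,c_m)$. So \eqref{e:contact} defines an algebraic set of codimension at least $m$.

Since $m>dq$, the union of these sets over all $\gamma$ has positive codimension. The conditional law of the jet of $g=f_1^{-1}$ at $x_1$ is absolutely continuous, so it gives this union measure zero. Every curve at $x$ contracted at rate $\kappa$ has the form $f_1^{-1}\circ\gamma$ with $\gamma\in\Gamma$, and the proof is complete.
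\end{proof}

\subsection{Examples}

\begin{example}\label{ex:linear}
Let $\mu$ be a compactly supported measure on $\mathrm{SL}(d+1,\R)$ whose support generates a Zariski dense semigroup. Its action on $\R\mathbb P^d$ is mostly contracting, and the limit set $X_0$ is the unique minimal set~\cite{BQ}. We check condition (a) of Theorem~\ref{t:contr}.

Suppose that an open piece of $X_0$ lies in $\{G=0\}$, where $dG\ne0$. This piece contains the attracting fixed point of a proximal element of the semigroup. In a suitable affine chart, that element is a linear map $A$ of spectral radius less than $1$. Let $P$ be the Taylor polynomial of $G$ of large degree $t$ at the fixed point. For $y\in X_0$ in the chart, $P(A^ny)=O(\|A^n\|^{t+1})$, while $\|P\circ A^n\|\ge c\|A^{-n}\|^{-1}$. A limit of the normalized polynomials $P\circ A^n$ thus vanishes on $X_0$ in this chart. The Zariski closure of $X_0$ is then a proper invariant subset, contrary to Zariski density.

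Hence this system is H\"older near smooth submanifolds, and so are all its $C^\infty$-small nonlinear perturbations.
\end{example}

\begin{example}\label{ex:sharp}
By a theorem of Sadovskaya~\cite{Sa}, there is a $C^\infty$ circle diffeomorphism $g$ with irrational rotation number whose invariant measure $\nu_g$ has lower pointwise dimension zero almost everywhere. The measure $\nu_g$ has no atoms and is not degenerate, but it is not H\"older. So the absence of an invariant measure is needed in Theorem~\ref{t:main}(a).

Now consider the maps $g\times h$ of the two-torus, where $h$ is a random projective map as in Example~\ref{ex:linear} with $d=1$, and $\nu'$ is its stationary measure. There is no common invariant measure. The law of the second coordinate converges to $\nu'$ from every initial point, so $\nu_g\times\nu'$ is the only stationary measure. Both factors are non-atomic, and hence the product charges no smooth curve. Nevertheless, the H\"older bound fails for almost every circle $\{x\}\times\R\mathbb P^1$. Here $\lambda_1=0>\lambda_2$ and the stable direction is vertical, so the third alternative in Corollary~\ref{c:surface} is needed as well.
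\end{example}

\begin{thebibliography}{99}

\bibitem{AG} R.~Aoun, Y.~Guivarc'h, \emph{Random matrix products when the top Lyapunov exponent is simple}, J. Eur. Math. Soc. 22 (2020), 2135--2182.

\bibitem{BY} A.~Banaji, H.~Yu, \emph{Fourier transform of nonlinear images of self-similar measures: qualitative aspects}, arXiv:2606.09743.

\bibitem{BM} P.~G.~Barrientos, D.~Malicet, \emph{Mostly contracting random maps}, arXiv:2412.03729.

\bibitem{BHZ} T.~B\'enard, W.~He, H.~Zhang, \emph{Khintchine dichotomy and Schmidt estimates for self-similar measures on $\R^d$}, arXiv:2508.09076.

\bibitem{BZ} T.~B\'enard, Z.~Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

\bibitem{BQ} Y.~Benoist, J.-F.~Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{BLOR} A.~Brown, H.~Lee, D.~Obata, Y.~Ruan, \emph{Absolute continuity of stationary measures for random surface dynamics}, arXiv:2510.26194.

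\bibitem{BRH} A.~Brown, F.~Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017), 1055--1132.

\bibitem{Bu} D.~Burguet, \emph{A proof of Yomdin--Gromov's algebraic lemma}, Israel J. Math. 168 (2008), 291--316.

\bibitem{DFSU} T.~Das, L.~Fishman, D.~Simmons, M.~Urba\'nski, \emph{Extremality and dynamically defined measures, part II: measures from conformal dynamical systems}, arXiv:1508.05592.

\bibitem{FK} D.-J.~Feng, A.~K\"aenm\"aki, \emph{Self-affine sets in analytic curves and algebraic surfaces}, arXiv:1612.07136.

\bibitem{FR} Z.~Feng, A.~Rapaport, \emph{Dimension of self-conformal measures associated to an exponentially separated holomorphic IFS}, arXiv:2608.17137.

\bibitem{GKM} A.~Gorodetski, V.~Kleptsyn, G.~Monakov, \emph{H\"older regularity of stationary measures}, arXiv:2209.12342.

\bibitem{GK} V.~P.~H.~Goverse, V.~Kleptsyn, \emph{Atomic physical measures for non-invertible random dynamical systems}, arXiv:2607.11421.

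\bibitem{Gr} M.~Gromov, \emph{Entropy, homology and semialgebraic geometry}, S\'eminaire Bourbaki, Ast\'erisque 145--146 (1987), 225--240.

\bibitem{Gu} Y.~Guivarc'h, \emph{Produits de matrices al\'eatoires et applications aux propri\'et\'es g\'eom\'etriques des sous-groupes du groupe lin\'eaire}, Ergodic Theory Dynam. Systems 10 (1990), 483--512.

\bibitem{KLW} D.~Kleinbock, E.~Lindenstrauss, B.~Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. 10 (2004), 479--523.

\bibitem{Le} F.~Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in: Lyapunov exponents, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem{LQ} P.-D.~Liu, M.~Qian, \emph{Smooth ergodic theory of random dynamical systems}, Lecture Notes in Math. 1606, Springer, 1995.

\bibitem{Sa} V.~Sadovskaya, \emph{Dimensional characteristics of invariant measures for circle diffeomorphisms}, Ergodic Theory Dynam. Systems 29 (2009), 1979--1992.

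\bibitem{Wi} D.~Winter, \emph{Mixing of frame flow for rank one locally symmetric spaces and measure classification}, arXiv:1403.2425.

\bibitem{Yo} Y.~Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987), 285--300.

\end{thebibliography}

\end{document}
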